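# Non-uniqueness of shock-free entropy solutions of the one-dimensional Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cauchy problem for the one-dimensional Euler equations of an ideal gas, with any adiabatic exponent $\gamma>1$, can have a continuum of entropy solutions. The data are arbitrarily close to a constant state. The initial velocity and pressure are Lipschitz, and the initial density is $C^\alpha$ for every $\alpha<1$. The solutions are $C^\alpha$ for every $\alpha<1$, are uniform limits of smooth solutions, and produce no entropy. By weak–strong uniqueness, this range of Hölder exponents is optimal.

## 1. Introduction

Consider the equations of an ideal gas,
$$
\begin{aligned}
&\varrho_t+(\varrho u)_{\mathsf x}=0,\qquad (\varrho u)_t+(\varrho u^2+p)_{\mathsf x}=0,\\
&\Big(\tfrac12\varrho u^2+\tfrac{p}{\gamma-1}\Big)_t+\Big(\tfrac12\varrho u^3+\tfrac{\gamma pu}{\gamma-1}\Big)_{\mathsf x}=0 .
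\end{aligned}\tag{1.1}
$$
For $\varrho,p>0$ this system is strictly hyperbolic, its acoustic fields are genuinely nonlinear, and $-\varrho\log(p\varrho^{-\gamma})$ is a strictly convex entropy. A basic question is whether, in one space dimension, the entropy inequality selects a unique bounded solution. See Open Problem 6 in Bressan's survey [2].

### Previous results

Uniqueness is known in the following settings.

- Lipschitz solutions are unique among bounded entropy solutions (Dafermos and DiPerna; see [13, Ch. 5]).
- Admissible solutions of small total variation are unique [3, 4]. For gas dynamics they are unique even among bounded entropy solutions with strong traces [6, 7].
- For genuinely nonlinear $2\times2$ systems, Cheng, Faile and Krupa [10] proved that small periodic $C^\alpha$ solutions are unique when $\alpha>1/2$.

In several dimensions uniqueness fails (see [11]), by a method that does not apply in one dimension. The known one-dimensional counterexamples include the following.

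- Sever [20] built a special $5\times5$ system with non-unique self-similar entropy solutions.
- Krupa [16] constructed non-unique Liu-admissible solutions of a $p$-system. Chen, Vasseur and Yu [9] constructed non-unique continuous solutions for a class of $2\times2$ systems. Neither construction gives an entropy inequality.
- Recently Krupa [17] obtained non-unique entropy solutions of a $p$-system. The pressure law is found by computer and is not genuinely nonlinear. The solutions are merely bounded and lack strong traces.

The paper [17] also proves that the $T_N$ configurations behind its construction do not exist for genuinely nonlinear $p$-systems. It asks whether non-uniqueness can occur without a drop in the regularity class of the solutions.

### The new result

**Theorem 1.** Let $\gamma>1$, $T>0$, $\varepsilon>0$ and $0<\alpha_0<1$. Let $(\bar\varrho,\bar u,\bar p)$ be a constant state with $\bar\varrho,\bar p>0$. There are data $(\varrho_0,u_0,p_0)$, equal to this state outside a compact set, such that $\varrho_0\in C^\alpha$ for every $\alpha<1$ and
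$$
\|\varrho_0-\bar\varrho\|_{C^{\alpha_0}}+\|(u_0-\bar u,\,p_0-\bar p)\|_{W^{1,\infty}}\le\varepsilon ,
$$
for which (1.1) has a family of weak solutions on $[0,T]\times\mathbb R$, indexed by $s\in[\frac12,1]$, with the following properties.

1. Any two of them differ at every time $t\in(0,T]$.
2. Each stays within $\varepsilon$ of the constant state and belongs to $C^\alpha([0,T]\times\mathbb R)$ for every $\alpha<1$. Its velocity and pressure are Lipschitz outside every neighbourhood of the point $(0,0)$.
3. Each is a uniform limit of $C^\infty$ solutions of (1.1). In particular, it satisfies the entropy equality for every entropy–entropy flux pair.

To my knowledge, this is the first one-dimensional non-uniqueness theorem for entropy solutions with a physical equation of state, the first for entropy solutions of small amplitude, and the first for continuous entropy solutions.

The theorem has several consequences.

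- The Hölder exponent is sharp. Lipschitz data have a Lipschitz solution for a short time, and weak–strong uniqueness then excludes property 1.
- The entropy inequality, the Lax and Liu conditions, and the strong trace property do not together imply uniqueness. Neither does any criterion that accepts smooth solutions and is closed under uniform convergence.
- The $C^\alpha$ uniqueness theorem of [10] does not extend to (1.1), for any $\alpha<1$.
- Viewed as plane waves, the solutions give non-uniqueness in $C^\alpha$, for all $\alpha<1$, for the full Euler system in every dimension.

The theorem does not address $BV$ data, the isentropic system, or vanishing viscosity with fixed data.

### Idea of the proof

We do not use convex integration. An oscillating entropy profile reflects sound of the matching frequency. We use such *gratings* to build cavities that accumulate at the origin. Cavity $k$ traps a *signal* mode of frequency $\omega_k=(3/2)^k$, and it also resonates at the *pump* frequency $\omega_k+\omega_{k+1}$.

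During the time interval $[\frac1{k+1},\frac1k]$ a pump wave passes through cavity $k$. Outside the cavity it is too weak to form a shock. Inside, resonance makes it strong enough to amplify signal $k+1$ and transfer it to signal $k$. A perturbation of size zero at infinite frequency therefore becomes visible in finite time.

Several ingredients have known ancestors:

- The resonance of sound with entropy waves goes back to Majda and Rosales [19].
- Evolving in space to obtain shock-free flows is taken from Temple–Young [21] and Chen–Young [8].
- Castro and Zuazua [5] concentrated linear waves near a point using Hölder coefficients.
- Our trapped mode is the Jackiw–Rebbi zero mode [14], and the amplifier is the parametric amplifier of nonlinear optics.
- For incompressible flow, non-uniqueness is linked to instability in [1, 15, 22], and to a cascade from infinite frequency in [12].

From the theory of symmetrizable hyperbolic systems we use only standard facts about smooth solutions [18, Ch. 2]. They exist locally, depend continuously on the data, and have finite propagation speed. They continue as long as their gradient stays bounded and their values stay in a compact set of admissible states.

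## 2. The medium

### 2.1. Reduction

Write $p=1+P$ and
$$
w(P)=\gamma\big(1-(1+P)^{-1/\gamma}\big)=P-\tfrac{\kappa}{2}P^2+O(P^3),\qquad \kappa=1+1/\gamma .
$$
For a positive function $b(x)$, consider
$$
w(P)_t+b^{-1}u_x=0,\qquad u_t+bP_x=0 . \tag{2.1}
$$
Put $d\mathsf y=dx/b$ and $1/\varrho=\gamma b^2p^{-1/\gamma}$. Then (2.1) reads $(1/\varrho)_t=u_{\mathsf y}$, $u_t+p_{\mathsf y}=0$, and $p\varrho^{-\gamma}$ is independent of $t$. These are the Lagrangian gas equations. Thus a smooth solution of (2.1) with smooth $b$ gives a smooth solution of (1.1), through the change of variable
$$
d\mathsf x=u\,dt+(b\varrho)^{-1}dx . \tag{2.2}
$$

### 2.2. Parameters

We work with integers $K\le k\le n$, where $K$ is large. At the end we fix $K$ and let $n\to\infty$. Unless stated otherwise, constants $C,c>0$ depend only on $\gamma$. **The notation $o(\cdot)$ refers to $K\to\infty$, uniformly in $k$ and $n$.**

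Set
$$
r=\tfrac32,\qquad \omega_j=r^j,\qquad \Omega_j=\omega_j+\omega_{j+1}=\tfrac52r^j,
$$
$$
x_j=e^{-j^{1/3}},\qquad B_j=9j^{2/3}/x_j,\qquad t_j=1/j,\qquad \tau_j=t_j-t_{j+1}.
$$
We use constantly that each of $k,\ 1/x_k,\ \omega_k,\ e^{k^{4/3}}$ grows faster than every power of the preceding one.

Let $\mathcal N=\{\pm\omega_j,\pm\Omega_j:K-1\le j\le n+1\}$. We call $\pm\omega_j$ the signal frequencies and $\pm\Omega_j$ the pump frequencies of *level* $j$. Consecutive positive elements of $\mathcal N$ have ratio at least $10/9$.

Put $Y_\nu=2j^{1/3}$ for a signal frequency and $Y_\nu=j^{1/3}/20$ for a pump frequency. Fix an even smooth function $0\le\zeta\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $\nu$ of level $j$, define the grating
$$
m_\nu(x)=-B_j\tanh\big(B_j(x-x_j)\big)\,\zeta\big(B_j(x-x_j)/Y_\nu\big).
$$
The medium is
$$
\beta=\sum_{\nu\in\mathcal N}m_\nu e^{-2i\nu x},\qquad b(x)=\exp\Big(2\int_{-\infty}^x\beta\Big).
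$$
Both functions are real and smooth. We have
$$
|m_\nu|\le B_j,\qquad \|m_\nu'\|_{L^1}\le CB_j,\qquad \|m_\nu\|_{L^1}\le 8j^{1/3}.
$$
The primitive of $m_\nu e^{-2i\nu x}$ is therefore $O(B_j/\omega_j)$, with derivative $O(B_j)$. For each fixed $\alpha<1$ this gives
$$
\|\log b\|_{C^\alpha}\le C\sum_{j\ge K-1}B_j\omega_j^{\alpha-1}=o(1). \tag{2.3}
$$

A grating of level $j$ is supported where $x>0$ and $|\log x+j^{1/3}|\le\frac12j^{-1/3}$. Write $I_R=\{x:B_k|x-x_k|\le R\}$. The following facts are immediate.

**(G1)** A grating of level $i<j/2$ lies to the right of the gratings of level $j$.

**(G2)** For fixed $l$, we have $B_k(x_{k+l}-x_k)=-3l+o(1)$. For fixed $R$ and large $K$, a grating that meets $I_R$ has level $j$ with $|j-k|\le2k^{1/3}$ and $B_j/B_k=1+o(1)$.

Since $2\log r<5/6$, (G2) gives
$$
|\beta|\le Ck^{1/3}B_k,\qquad |\beta'|\le CB_k\omega_kx_k^{-5/6}\qquad\text{on } I_R. \tag{2.4}
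$$

### 2.3. Linear waves

For $f=(q,v)$ let $\|f\|^2=\int (b|q|^2+b^{-1}|v|^2)\,dx$, with inner product linear in the first slot. The linearization of (2.1) at rest is $f_t=iHf$, where
$$
iH(q,v)=(-b^{-1}v_x,\,-bq_x).
$$
The operator $H$ is self-adjoint with domain $W^{1,2}$, and $H\bar f=-\overline{Hf}$. For real $\xi$, put
$$
Z=\big(e^{i\xi x}(b^{1/2}q+b^{-1/2}v),\ e^{-i\xi x}(b^{1/2}q-b^{-1/2}v)\big). \tag{2.5}
$$
The ordinary differential equation $Hf=\xi f$ becomes
$$
Z_1'=\beta e^{2i\xi x}Z_2,\qquad Z_2'=\beta e^{-2i\xi x}Z_1 . \tag{2.6}
$$
Let $\Phi(x,x';\xi)$ be its propagator.

Call $\nu\in\mathcal N$ *resonant* for $\xi$ if $|\xi-\nu|<|\nu|/20$. There is at most one such $\nu$. Let $\Phi^0$ be the propagator obtained by replacing $\beta e^{\pm2i\xi x}$ with $m_\nu e^{\pm2i(\xi-\nu)x}$, and let $\mathcal I=\big|\int_{x'}^x|m_\nu|\big|$. If no frequency is resonant, put $\Phi^0=\mathrm{Id}$ and $\mathcal I=0$.

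**Lemma 2.1.** We have
$$
|\Phi^0|\le e^{\mathcal I},\qquad |\Phi-\Phi^0|\le C(\omega_K+|\xi|)^{-1/2}e^{\mathcal I}.
$$
If the resonant frequency $\nu$ has level $j$ and $|\xi-\nu|\ge B_j^2$, then $|\Phi|\le C$.

*Proof.* Write the matrix of (2.6) as $M+G'$, where $M$ is the resonant part and $G(-\infty)=0$. A non-resonant frequency $\nu'$ of level $i$ satisfies $|\xi-\nu'|\ge\max(\omega_i,|\xi|)/21$. Integrating by parts, we see that it contributes at most $CB_i/\max(\omega_i,|\xi|)$ to $G$. By (G1), this contribution vanishes on all gratings of level greater than $2i$. Hence
$$
\sup|G|+\int(|M|+|G'|)|G|\le C\sum_{i\ge K-1}\frac{i^2B_i}{\max(\omega_i,|\xi|)}\le C(\omega_K+|\xi|)^{-1/2}.
$$
The substitution $Z=(\mathrm{Id}+G)\tilde Z$ gives
$$
\tilde Z'=\big[M+(\mathrm{Id}+G)^{-1}(MG-GM+G'G)\big]\tilde Z ,
$$
and Gronwall's inequality proves the first two bounds. For the last bound, include the resonant term in $G$ as well and take $M=0$. This adds at most $Cj^2/B_j=o(1)$ to the sum above. ∎

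For $\nu>0$ of level $j$, let $\varphi_\nu(x)=\exp\int_{x_j}^xm_\nu$. It equals $\operatorname{sech}(B_j(x-x_j))$ when $B_j|x-x_j|\le Y_\nu$, and it is at most $2e^{-Y_\nu}$ elsewhere.

Let $\psi_\nu$ solve the differential equation $H\psi_\nu=\nu\psi_\nu$ with $Z(x_j)=(1,1)$. The corresponding solution of the reduced system is $(\varphi_\nu,\varphi_\nu)$. By Lemma 2.1, uniformly on $\mathbb R$,
$$
\psi_\nu=\varphi_\nu\cdot\big(b^{-1/2}\cos\nu x,\ -ib^{1/2}\sin\nu x\big)+O(\omega_j^{-1/3}). \tag{2.7}
$$
Define the *signal mode* $e_j$ as the positive multiple of $\zeta(B_j(x-x_j)/Y_{\omega_j})\psi_{\omega_j}$ with norm one. Where the cutoff varies, $|\psi_{\omega_j}|\le Cx_j^2$. Therefore
$$
\begin{gathered}
\big\|e_j-(B_j/2)^{1/2}\operatorname{sech}(B_j(x-x_j))\,(\cos\omega_jx,\,-i\sin\omega_jx)\big\|=o(1),\\
\|(H-\omega_j)e_j\|=\|(H+\omega_j)\bar e_j\|\le CB_jx_j^2=o(1).
\end{gathered}\tag{2.8}
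$$
By self-adjointness, distinct members of the family $\{e_j,\bar e_j\}$ have inner product $o(1)$. We write $e(\omega_j)=e_j$ and $e(-\omega_j)=\bar e_j$.

## 3. Averaging

This section shows that, on average, pump $k$ acts only on the two modes $e_k$ and $e_{k+1}$. Write $B=B_k$ and $\Omega=\Omega_k$.

**Lemma 3.1.** Consider a sequence of $(K,k,n,\xi,f)$ with $K\to\infty$, $\|f\|\le1$ and $\|(H-\xi)f\|=o(B)$. Along a subsequence, one of the following holds.

(a) $\|f\|_{L^2(I_R)}\to0$ for every $R$.

(b) There is $\nu\in\mathcal N$, with $\nu/\omega_k$ constant along the subsequence, such that $\xi-\nu=o(B)$. Moreover, if $\nu$ is a signal frequency, then $\|f-\langle f,e(\nu)\rangle e(\nu)\|_{L^2(I_R)}\to0$ for every $R$.

*Proof.* Define $Z$ by (2.5), and regard $B^{-1/2}Z$ as a function of $y=B(x-x_k)$. It is bounded in $L^2(dy)$, and it solves the rescaled system (2.6) with an error that tends to zero in $L^2(dy)$.

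On bounded $y$-intervals, $\mathcal I$ is bounded by (G2). By Lemma 2.1 and Duhamel's formula, $B^{-1/2}Z$ is locally bounded, and it is locally uniformly $o(1)$-close to a solution of the reduced system.

Let $\nu$ be resonant for $\xi$ and put $\lambda=(\xi-\nu)/B$. If there is no resonant frequency, then $\Phi^0=\mathrm{Id}$. If $|\lambda|\to\infty$, an integration by parts gives $\Phi^0\to\mathrm{Id}$ locally. In both cases any limit of $B^{-1/2}Z$ is constant and square integrable, so (a) holds.

Otherwise we may assume that $\lambda$ converges, and we denote the limit by $\lambda$ too. By (G2) we may also assume that $m_\nu/B$ converges locally uniformly to a function $m(y)$. There are two possibilities: $m$ is constant, or $\nu$ has level $k+l$ with $l$ fixed and $m=-\tanh(y+3l)$.

Along a subsequence, $B^{-1/2}(e^{-i(\xi-\nu)x}Z_1,\,e^{i(\xi-\nu)x}Z_2)$ converges locally uniformly. The sum $F_+$ and difference $F_-$ of the components of the limit lie in $L^2(\mathbb R)$ and satisfy
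$$
F_+'-mF_+=-i\lambda F_-,\qquad F_-'+mF_-=-i\lambda F_+ .
$$
If $m$ is constant, they vanish and (a) holds.

If $m=-\tanh(y+3l)$, then $m^2-m'=1$, so $F_-''=(1-\lambda^2)F_-$. Hence $F_-=0$, $F_+$ is a multiple of $\operatorname{sech}(y+3l)$, and $\lambda F_+=0$. If $F_+=0$ we have (a). Otherwise $\lambda=0$, and (b) follows from (2.8) after fixing the sign and type of $\nu$ along a subsequence. ∎

Define
$$
\mathcal V(x)=\operatorname{sech}(B(x-x_k))\cos\Omega x,\qquad V(q,v)=(\mathcal Vq,0),
$$
$$
V^0f=c_0\big(\langle f,\bar e_{k+1}\rangle e_k+\langle f,\bar e_k\rangle e_{k+1}\big),\qquad c_0=\tfrac18\int\operatorname{sech}^2y\,\operatorname{sech}(y+3)\,dy>0 .
$$
The product $\cos\Omega x\cos\omega_kx\cos\omega_{k+1}x$ has mean $1/4$. So (2.8) gives
$$
\langle V\bar e_k,e_{k+1}\rangle=c_0+o(1),\qquad \langle V\bar e_{k+1},e_k\rangle=c_0+o(1). \tag{3.1}
$$

**Lemma 3.2.** For every $\epsilon>0$ there is $D$ such that, for $K$ large and $D\le Bh\le2D$,
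$$
\Big\|\frac1h\int_0^he^{i\Omega t}e^{-itH}Ve^{itH}\,dt-V^0\Big\|\le5\epsilon .
$$

*Proof.* Put $N=V-V^0$. We claim that there is $\delta>0$ such that, for $K$ large,
$$
\|\mathbf 1_{J+\Omega}(H)\,N\,\mathbf 1_J(H)\|\le\epsilon\quad\text{for every interval $J$ of length at most }3\delta B. \tag{3.2}
$$
Suppose not. Then there are sequences of unit vectors $f,f'$ and real numbers $\xi$, with $K\to\infty$, such that
$$
\|(H-\xi)f\|+\|(H-\xi-\Omega)f'\|=o(B),\qquad |\langle Nf,f'\rangle|\ge\epsilon .
$$
The operator $N$ is localized: $\|N\mathbf 1_{I_R^c}\|+\|\mathbf 1_{I_R^c}N\|\le Ce^{-R}+o(1)$. Hence neither sequence can be in case (a) of Lemma 3.1. Case (b) gives frequencies with $\nu'-\nu-\Omega=o(B)$. Since $\nu/\omega_k$ and $\nu'/\omega_k$ are constant and $B=o(\omega_k)$, we have exactly
$$
\nu'/\omega_k-\nu/\omega_k=\tfrac52=1+r .
$$

Each term on the left has the form $\pm r^l$ or $\pm\frac52r^l$. A nonzero integer Laurent polynomial that vanishes at $3/2$ has an even top coefficient and a bottom coefficient divisible by $3$. The absolute values of its coefficients therefore sum to at least $5$. There are three cases.

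- Two pump frequencies would give $\pm r^l\pm r^{l'}-1=0$. This would have to hold identically in $r$, which is impossible.
- One pump frequency and one signal frequency are excluded by the $5$-adic valuation.
- Two signal frequencies give $\pm r^l\pm r^{l'}-1-r=0$ identically in $r$. Thus $\{-\nu,\nu'\}=\{\omega_k,\omega_{k+1}\}$.

In the last case, Lemma 3.1(b) and (3.1) give $\langle Nf,f'\rangle\to0$. This contradiction proves (3.2).

Now put $N(t)=e^{i\Omega t}e^{-itH}Ne^{itH}$. Choose a probability density $\phi_0$ whose Fourier transform is supported in $[-\frac12,\frac12]$. Let $\phi(t)=\delta B\phi_0(\delta Bt)$ and $\tilde N=\int\phi(t)N(t)\,dt$.

Partition $\mathbb R$ into consecutive intervals $J_l$ of length $\delta B$. By the spectral theorem, the block $\mathbf 1_{J_{l'}+\Omega}(H)\tilde N\mathbf 1_{J_l}(H)$ vanishes if $|l-l'|>1$. The other blocks have norm at most $\epsilon$ by (3.2). Hence $\|\tilde N\|\le3\epsilon$, and
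$$
\Big\|\frac1h\int_0^hN(t)\,dt\Big\|\le3\epsilon+\frac{C}{h}\big\|\mathbf 1_{[0,h]}-\phi*\mathbf 1_{[0,h]}\big\|_{L^1}\le4\epsilon
$$
once $\delta D$ is large. Finally, (2.8) gives $e^{i\Omega t}e^{-itH}V^0e^{itH}=V^0+o(1)$ for $0\le t\le h$. ∎

We need the same conclusion when the sound speed varies, with no loss of derivatives.

**Lemma 3.3.** Fix $\epsilon,C_1>0$. Take $D,h$ as in Lemma 3.2, and take $K$ large depending on $\epsilon$ and $C_1$. Let $f=(q,v)$ be real and Lipschitz on $[t_*,t_*+h]\times\mathbb R$, and suppose that
$$
\mu q_t+b^{-1}v_x=g,\qquad v_t+bq_x=0,\qquad \|f(t)\|\le1,\qquad\|g(t)\|_{L^2}\le C_1k^2 .
$$
Assume that $\mu$ is smooth and that $\omega_k|\mu-1|+|\nabla_{t,x}\mu|\le C_1k^2$ for $0\le x\le2x_k$. Put $A_j=e^{-i\omega_jt_*}\langle f(t_*),e_j\rangle$. Then, for $\{j,j'\}=\{k,k+1\}$,
$$
\frac1h\int_{t_*}^{t_*+h}\sin(\Omega t)\,\langle Vf,f\rangle\,dt=-2c_0\operatorname{Im}(A_kA_{k+1})+O(\epsilon), \tag{3.3}
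$$
$$
\frac1h\int_{t_*}^{t_*+h}\cos(\Omega t)\,e^{-i\omega_jt}\langle Vf,e_j\rangle\,dt=\frac{c_0}{2}\bar A_{j'}+O(\epsilon). \tag{3.4}
$$

*Proof.* First consider the free wave $f^0(t)=e^{i(t-t_*)H}f(t_*)$. Since $f$ is real, $\langle f,\bar e_j\rangle=\overline{\langle f,e_j\rangle}$. By Lemma 3.2, the average of $e^{i\Omega t}\langle Vf^0,f^0\rangle$ is $2c_0\overline{A_kA_{k+1}}+O(\epsilon)$. Taking imaginary parts gives (3.3) for $f^0$.

For (3.4), write $\cos\Omega t=\frac12(e^{i\Omega t}+e^{-i\Omega t})$ and use (2.8). By Lemma 3.2, the first exponential gives the main term. By the adjoint of that estimate, the second contributes $O(\epsilon)$, because $V^0e_j=o(1)$.

It remains to compare $f$ with $f^0$. At a cost $O(\epsilon)$, multiply $\mathcal V$ by $\zeta(2B(x-x_k)/R)$ with $R=R(\epsilon)$, so that it is supported in $I_R$. At a cost $o(1)$, replace $e_j$ by its approximation in (2.8). From now on constants may depend on $\epsilon$ and $C_1$, and time is measured from $t_*$.

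Let $c=\mu^{-1/2}$ and $R_\pm=b^{1/2}q/c\pm b^{-1/2}v$. Then
$$
(\partial_t\pm c\partial_x)R_\pm=\pm c\beta R_\mp+O(k^2|f|+|g|).
$$
We work in the characteristic trapezoid with base $I_{R+5D}$ and height $h$. It contains $[0,h]\times I_R$ and lies in $0\le x\le 2x_k$.

Let $\theta_\pm(t,x)$ be the foot at $t=0$ of the characteristic of speed $\pm c$ through $(t,x)$. Define new coordinates by $x'\mp t'=\theta_\pm$. The characteristic equation and its linearization give
$$
(t',x')=(t,x)+O(k^2h/\omega_k),\qquad \frac{\partial(t',x')}{\partial(t,x)}=\mathrm{Id}+O(k^2h).
$$
Also $\partial_t\pm c\partial_x=c\,(\partial_x\theta_\mp)(\partial_{t'}\pm\partial_{x'})$. Using (2.4), we obtain
$$
(\partial_{t'}\pm\partial_{x'})R_\pm=\pm\beta(x')R_\mp+O\big(k^3x_k^{-5/6}|f|+|g|\big).
$$
Without the error term, this is the unitary evolution $f_t=iHf$ written in the variables $b^{1/2}q\pm b^{-1/2}v$. The error has space-time $L^2$ norm $o(B)h^{1/2}$.

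The image of the trapezoid contains the backward characteristic triangle of each of its points, so Duhamel's formula applies there. Since $Bh\le2D$, the functions $R_\pm$ differ from the corresponding components of $f^0(t',x')$ by $o(h^{1/2})$ in space-time $L^2$.

Finally, change variables in the integrals (3.3) and (3.4). The Jacobian is $1+o(1)$. The test functions have Lipschitz constant $O(\omega_k)$ relative to their size, so their relative change is $O(k^2h)=o(1)$. The top boundary moves by $o(h)$, which is harmless because $\|f^0(t')\|\le1$. The averages for $f$ and $f^0$ therefore differ by $o(1)$. ∎

## 4. The pumps

Fix $\chi\in C_c^\infty(\frac13,\frac23)$ with $\chi\ge0$, $\int\chi=1$ and $|\hat\chi(\eta)|\le Ce^{-c|\eta|^{1/2}}$. The standard bump function has this decay. Put
$$
\chi_k(t)=\chi\Big(\frac{t-t_{k+1}}{\tau_k}\Big),\qquad a_k=\frac{20}{\kappa c_0\sqrt r\,\omega_k\tau_k},\qquad \epsilon_k=e^{-k^{1/3}/30}.
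$$
Thus $a_k\omega_k$ is comparable to $k^2$. The core of pump $k$ is
$$
U_k^*(t,x)=\mathbf 1_{[0,2x_k]}(x)\operatorname{Re}\big[a_k\chi_k(t)e^{i\Omega_kt}\psi_{\Omega_k}(x)\big].
$$
We consider the forced system
$$
w(P)_t+b^{-1}u_x=F,\qquad u_t+bP_x=0. \tag{4.1}
$$

**Lemma 4.1.** There is a smooth real solution $U_k$ of (4.1) on $\mathbb R\times[-1,1]$, with forcing $F_k$, such that:

1. $U_k$ and $F_k$ vanish unless $\operatorname{dist}(t,\operatorname{supp}\chi_k)\le|x|$;
2. $|\partial_t^j(U_k-U_k^*)|\le\epsilon_k\omega_k^{j-1}$ for $0\le j\le3$;
3. $|\partial_t^jF_k|\le e^{-k^{4/3}/50}$ for $0\le j\le2$.

*Proof.* We treat $x$ as the evolution variable. Write $\Omega=\Omega_k$, $a=a_k$ and $\psi=\psi_\Omega$. Let $1/E$ be the constant value of $\varphi_\Omega$ outside its grating. Then
$$
\exp\|m_\Omega\|_{L^1}=E^2,\qquad \tfrac12x_k^{-1/20}\le E\le x_k^{-1/10}.
$$

*Step 1: the linear propagator.* Let $S(x,x';\xi)$ be the propagator of $Hf=\xi f$ in the variables $(q,v)$. Define
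$$
d(\xi)=\operatorname{dist}(\xi,\Omega\mathbb Z)+|\xi|/\Omega .
$$
This function is even, subadditive and $2$-Lipschitz. Let $M(x')=E^2$ on $[0,2x_k]$ and $M(x')=1$ elsewhere. We claim that, for $x'$ between $0$ and $x$,
$$
|S(x,x';\xi)|\le CM(x')(1+d(\xi)). \tag{4.2}
$$
By Lemma 2.1, we need only consider $|\xi-\nu|<B_j^2$ for some $\nu\in\mathcal N$ of level $j$. If $\nu=\pm\Omega$, then $e^{\mathcal I}\le M(x')$, which suffices.

If $|\nu|<\Omega$, then $d(\nu)\ge|\nu|/9$. If $|\nu|>\Omega$, then $j>k$, and $\nu/\Omega$ is a non-integer whose denominator divides $5\cdot2^{j-k}$. In that case
$$
d(\nu)^3\ge\operatorname{dist}(\nu,\Omega\mathbb Z)\,(\nu/\Omega)^2\ge c\,r^k(r^2/2)^{j-k}\ge c\,(9/8)^j .
$$
In both cases $d(\xi)\ge c(9/8)^{j/3}-2B_j^2\ge e^{8j^{1/3}}\ge e^{\mathcal I}$. This proves (4.2).

*Step 2: norms.* For $f(t)=\int\hat f(\xi)e^{i\xi t}d\xi$ and $l\ge0$, set
$$
[f]_l=\int\big(1+d(\xi)/k^6\big)^l|\hat f(\xi)|\,d\xi .
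$$
Then $\sup|f|\le[f]_l$ and $[fg]_l\le[f]_l[g]_l$. Let $S(x,x')$ be the Fourier multiplier with symbol $S(x,x';\xi)$. It solves the linear problem in the $x$ direction, so it preserves real functions and enlarges supports by at most $|x-x'|$. Moreover,
$$
[\partial_tf]_{l-1}\le k^6\Omega[f]_l,\qquad [S(x,x')f]_{l-1}\le Ck^6M(x')[f]_l. \tag{4.3}
$$
We have $d(\Omega+\eta)\le1+2|\eta|$, $\tau_k^{-1}\le2k^2$ and $\log(1+y)\le\sqrt y$. So for $l\le3k$, the weight at $\xi=\Omega+\eta'/\tau_k$ is at most $C\exp(6|\eta'|^{1/2}/k)$. The decay of $\hat\chi$ then gives
$$
\int\big(1+d(\Omega+\eta)/k^6\big)^{3k}(1+|\eta|)^j|\hat\chi_k(\eta)|\,d\eta\le Ck^{2j},\qquad j=0,1,2. \tag{4.4}
$$

*Step 3: the linear pump.* Let $U^{(0)}(x)=\operatorname{Re}S(x,0)[a\chi_ke^{i\Omega t}\psi(0)]$. For $0\le x\le2x_k$, Duhamel's formula and the bound $|\psi|\le C$ give
$$
|S(x,0;\xi)\psi(0)-\psi(x)|\le Cx_kE^2(1+d(\xi))|\xi-\Omega| .
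$$
By (4.4), on this interval,
$$
[U^{(0)}-U_k^*]_{3k}\le Ck^4x_kE^2a\le a/E .
$$
At $x=0$ and $x=2x_k$ we have $|\psi|\le C/E$. Propagating outwards from these two points by (4.3), we get, for all $|x|\le1$,
$$
[U^{(0)}-U_k^*]_{3k-1}\le Ck^6a/E,\qquad [U^{(0)}(x)]_{3k-1}\le Ca\,\varpi(x). \tag{4.5}
$$
Here $\varpi=1$ on $[0,2x_k]$ and $\varpi=k^6/E$ elsewhere.

*Step 4: iteration.* Let $Q(P)=w(P)-P$. It is analytic and vanishes to second order at $0$. Hence, for functions of small norm,
$$
[Q(f)-Q(g)]_l\le C([f]_l+[g]_l)[f-g]_l,
$$
with $C$ independent of $l$. For $0\le i<k$, define
$$
U^{(i+1)}(x)=U^{(0)}(x)-\int_0^xS(x,x')\big(0,\ b\,\partial_tQ(P^{(i)})\big)(x')\,dx' ,
$$
and let $\Delta_i=\sup_{|x|\le1}[U^{(i+1)}-U^{(i)}]_{3k-3-2i}$.

As long as $[U^{(i)}(x)]_{3k-1-2i}\le2Ca\varpi(x)$, with $C$ from (4.5), the bounds (4.3) give
$$
\Delta_0\le Ck^{12}\Omega a^2\int_{-1}^1M\varpi^2\le Ck^{26}aE^{-2},
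$$
$$
\Delta_i\le Ck^{12}\Omega a\Big(\int_{-1}^1M\varpi\Big)\Delta_{i-1}\le Ck^{20}E^{-1}\Delta_{i-1}\le E^{-1/2}\Delta_{i-1}.
$$
Thus $\sum_i\Delta_i\le a/E$, which closes the induction.

Take $U_k=U^{(k)}$. Its forcing is $F_k=\partial_t\big(Q(P^{(k)})-Q(P^{(k-1)})\big)$. Property 1 holds for every iterate. Property 2 follows from $[U_k-U_k^*]_{k-1}\le Ck^6a/E$ and (4.3). For $j\le2$,
$$
|\partial_t^jF_k|\le C(k^6\Omega)^3E^{-(k-1)/2}\le\exp\big(-k^{4/3}/40+Ck\big),
$$
which gives property 3. ∎

## 5. The background flow

Put $X_k=\tau_k/20$. For $|x|\le X_k$, the functions $U_k$ and $F_k$ are supported in the middle half of $[t_{k+1},t_k]$.

**Lemma 5.1.** There is a solution $U=(P,u)$ of (4.1) on $\mathbb R\times[-1,1]$ with $F=\sum_{k=K}^n\mathbf 1_{|x|\le X_k}F_k$. It is smooth off the support of $F$, and $\partial_t^jU$ is Lipschitz for every $j\ge0$. Moreover:

1. $U-\sum_kU_k^*$ and its first $t$-derivative are uniformly $o(1)$;
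2. $U=U_k$ on $[t_{k+1},t_k]\times[0,2x_k]$;
3. $|\partial_t^jU|\le\omega_n^j$ for $j=1,2,3$;
4. $U=0$ when $0\le t\le t_K$ and $|x|\ge\frac12$.

*Proof.* We treat $x\ge0$. The other side is the same, with $\beta=0$. For $x\le X_n$ put $U=\sum_kU_k$. For $X_k\le x\le X_{k-1}$ (up to $x=1$ when $k=K$), put
$$
U=\sum_{K\le j<k}U_j+U^{\rm out}.
$$
Here $U^{\rm out}$ solves the unforced system (2.1) in the $x$ direction, with data at $X_k$ chosen to make $U$ continuous. In other words, $U_k$ is added to $U^{\rm out}$ at $x=X_k$.

While $U^{\rm out}$ is small, finite propagation speed confines it to $-2x\le t\le t_k+2x$. Its support is then disjoint from those of the $U_j$ with $j<k$. So $U$ solves (4.1). Property 2 follows as well, since $2x_k<X_{k+1}$.

To estimate $U^{\rm out}$, put $\sigma(P)=w'(P)^{1/2}$ and $R_\pm=b^{1/2}\int_0^P\sigma\pm b^{-1/2}u$. Then
$$
(\partial_x\pm\sigma(P)\partial_t)R_\pm=\beta R_\mp . \tag{5.1}
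$$
Let $G(x)=\exp\int_x^1|\beta|$ and $N_j(x)=G(x)\max_\pm\sup_t|\partial_t^jR_\pm|$. Differentiate (5.1) in $t$ and integrate along characteristics. The factor $G$ absorbs the terms containing $\beta$. Between the points $X_k$ we get, in the integral sense,
$$
N_0'\le0,\qquad N_1'\le CN_1^2,\qquad N_2'\le C(N_1N_2+N_1^3),
$$
$$
N_3'\le C(N_1N_3+N_2^2+N_1^2N_2+N_1^4).
$$
At $X_k$, Lemma 4.1 shows that $N_j$ increases by at most $C\epsilon_kG(X_k)\omega_k^{j-1}$.

Only gratings of level at most $(3\log k)^3$ meet $[X_k,1]$. Therefore $G(X_k)\le\exp(C\log^4k)$, and
$$
\sum_{k\ge K}\epsilon_kG(X_k)=o(1).
$$
It follows that $N_0,N_1=o(1)$, $N_2=o(\omega_n)$ and $N_3=o(\omega_n^2)$. So the construction continues up to $x=1$, and properties 1 and 3 hold.

For $x\ge t_K$ we have $\beta=F=0$, so $R_\pm$ are constant along characteristics. At $x=t_K$ they vanish for $|t|>3t_K$. Both characteristics through a point with $0\le t\le t_K$ and $x\ge\frac12$ meet the line $x=t_K$ at such times. This proves property 4. ∎

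Extend $U$ by zero to $[0,t_K]\times\mathbb R$. By (2.7) and Lemmas 4.1 and 5.1, for $t\in[t_{k+1},t_k]$ we have $|U_t|\le Ck^2$ and
$$
\begin{aligned}
P_t&=-a_k\Omega_k\chi_k(t)\,\mathcal V(x)\sin\Omega_kt+o(k^2)&&\text{for all }x,\\
P&=a_k\chi_k(t)\,\mathcal V(x)\cos\Omega_kt+o(k^2/\omega_k)&&\text{for }0\le x\le2x_k .
\end{aligned}\tag{5.2}
$$

The bound in property 3 depends on $n$. However, the high-frequency pumps move away from the origin after use. We record this with a weight.

For $K\le k\le n$, define curves over $[-1,1]$ by
$$
\Gamma_k(0)=t_k,\qquad \Gamma_k'(x)=\operatorname{sgn}(x)\big(\sigma(P(\Gamma_k(x),x))-k^{-3}\big).
$$
They increase with $|x|$ and exceed $t_K$ for $|x|\ge\frac12$. Put $\Gamma_k=\infty$ for $|x|>1$. On $[0,t_K]\times\mathbb R$ define
$$
\Lambda_k=\omega_k^3,\qquad \Lambda(t,x)=\max\{\Lambda_k:K\le k\le n,\ t\le\Gamma_k(x)\}.
$$

**Lemma 5.2.** The curves are ordered, $\Gamma_{k+1}\le\Gamma_k$, and $|\partial_t^jP|\le\Lambda^{j/3}$ for $j=1,2,3$. For $t\in[t_{k+1},t_k]$ we have $\Lambda\ge\Lambda_k$, with equality if $|x|\le X_k$ and $t\ge t_{k+1}+\tau_k/4$.

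*Proof.* Let $\lambda_k$ be the characteristic curve given by
$$
\lambda_k(0)=t_k-\tau_k/8,\qquad \lambda_k'=\operatorname{sgn}(x)\,\sigma(P(\lambda_k,x)).
$$
By Lemma 5.1,
$$
\int_{-1}^1\sup_t|P_t|\,dx\le C+C\sum_kk^2x_k\le C .
$$
Since $k^{-3}=o(\tau_k)$, Gronwall's inequality gives $\lambda_k<\Gamma_k$ and $\Gamma_{k+1}<\Gamma_k$ on $[-1,1]$.

For $k<n$, let $U^{[k]}$ be the flow constructed as in Lemma 5.1, in the same medium, from the pumps $K,\dots,k$ only. The same proof gives $|\partial_t^jU^{[k]}|\le\omega_k^j$.

The region $t\ge\lambda_{k+1}(x)$ is a domain of determinacy for the evolution in $x$. In this region $U$ and $U^{[k]}$ have the same data at $x=0$ and the same forcing, so they coincide. This proves the derivative bounds where $\Lambda=\Lambda_k$. Where $\Lambda=\Lambda_n$, they are property 3 of Lemma 5.1.

The last statement follows from $\Gamma_k\ge t_k$ and $\Gamma_{k+1}(x)\le t_{k+1}+2|x|$. ∎

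## 6. One step of the cascade

Let $\tilde U=U+W$, with $W=(q,v)$, be a smooth solution of the **unforced** system (2.1), compactly supported in $x$. Put $\mu=w'(P+q)$ and $W_j=(q_j,v_j)=\partial_t^jW$. Define
$$
\mathcal E(t)=\sum_{j=0}^2\int\Lambda^{6-2j}\big(b\mu q_j^2+b^{-1}v_j^2\big)dx,
$$
$$
z_j(t)=\langle W(t),e_j\rangle,\qquad s_k=\Lambda_k^3|z_k(t_k)| ,
$$
where $\Lambda_{n+1}=\omega_{n+1}^3$. We say that $\tilde U$ is *prepared at $t_k$* if, at that time,
$$
|q|\le\tfrac14,\qquad \mathcal E\le6s_k^2,\qquad |z_{k-1}|\le\tfrac12|z_k| .
$$

**Proposition 6.1.** Let $K$ be large and $K\le k\le n$. Suppose that $\tilde U$ is prepared at $t_{k+1}$ and that $400^{-k}\le s_{k+1}\le1$. Then $\tilde U$ continues smoothly up to $t_k$, and
$$
|W|+|W_t|\le\omega_k^{-2}\quad\text{on }[t_{k+1},t_k]\times\mathbb R .
$$
Moreover, $\tilde U$ is prepared at $t_k$, and $s_{k+1}\le s_k\le400\,s_{k+1}$.

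*Proof.* Write $s=s_{k+1}$ and $\Omega=\Omega_k$. On this time interval, Lemmas 4.1 and 5.2 give
$$
\|\Lambda^3\partial_t^jF\|_{L^2}\le\omega_k^9e^{-k^{4/3}/50}=o(s),\qquad j\le2. \tag{6.1}
$$

*Step 1: a rough bound.* We work on a time interval on which $\mathcal E\le k$ and $|q|\le\frac14$, and we improve both bounds.

For $k\le l\le n$, the set $\Sigma_l=\{x:t\le\Gamma_l(x)\}$ is $\mathbb R$ or a union of two half-lines, and $\Lambda\ge\Lambda_l$ on it. Note that $\Sigma_k=\mathbb R$. Since $\partial_xq_j=-b^{-1}v_{j+1}$, Sobolev's inequality gives
$$
|q_0|+|q_1|\le C\Lambda_l^{-1}k^{1/2}=o(\omega_l^{-2})\quad\text{on }\Sigma_l. \tag{6.2}
$$

Subtract (4.1) from (2.1) and differentiate in $t$. For $j=0,1,2$,
$$
\mu\,\partial_tq_j+b^{-1}\partial_xv_j=g_j,\qquad\partial_tv_j+b\,\partial_xq_j=0, \tag{6.3}
$$
where
$$
g_j=\mu q_{j+1}-\partial_t^{j+1}\big(w(P+q)-w(P)\big)-\partial_t^jF .
$$
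The chain rule, Lemma 5.2 and (6.2) give
$$
g_j=(j+1)(\kappa+o(1))P_tq_j+O\Big(|q_j|+\Lambda\sum_{i<j}|q_i|+|\partial_t^jF|\Big). \tag{6.4}
$$
Also $\mu_t=-\kappa P_t+o(k^2)$. In particular,
$$
\|\Lambda^{3-j}g_j\|_{L^2}\le Ck^2\mathcal E^{1/2}+o(s). \tag{6.5}
$$
Equation (6.3) now bounds $\partial_xv_0$ and $\partial_xv_1$ in $L^2$ by $C\Lambda_k^{-1}k^{1/2}$. Together with (6.2), this gives $|W|+|W_t|\le\omega_k^{-2}$.

From (6.3),
$$
\partial_t\big(b\mu q_j^2+b^{-1}v_j^2\big)+2\partial_x(q_jv_j)=b\big(\mu_tq_j^2+2q_jg_j\big).
$$
Each power $\Lambda^{6-2j}$ is a nonnegative combination of the indicators of the sets $\{t\le\Gamma_l(x)\}$. On the boundary of such a set, (6.2) gives
$$
|\Gamma_l'|=\sigma(P)-l^{-3}\le\sigma(P+q)=\mu^{1/2}.
$$
The outgoing flux $b\mu q_j^2+b^{-1}v_j^2-2\Gamma_l'q_jv_j$ is therefore nonnegative. Hence
$$
\mathcal E(t)\le\mathcal E(t_{k+1})+\sum_{j=0}^2\int_{t_{k+1}}^t\!\int\Lambda^{6-2j}\,b\big(\mu_tq_j^2+2q_jg_j\big). \tag{6.6}
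$$
The inner integrals are at most $Ck^2\mathcal E+s^2$, and $\tau_k\le k^{-2}$. Gronwall's inequality gives
$$
\mathcal E\le Cs^2 .
$$
This and (6.2) improve the two assumed bounds. Equation (2.1) then yields $|\nabla_{t,x}\tilde U|\le Ck^2$, so the solution continues up to $t_k$.

By (5.2) and (6.5), Lemma 3.3 applies to each $\Lambda_k^{3-j}W_j/(Cs)$, with a fixed constant $C_1$.

*Step 2: the two modes.* Put $\hat W=(w(P+q)-w(P),\,v)$. Then
$$
\hat W_t=iHW-(F,0),\qquad W-\hat W=\big(\kappa Pq+O((P^2+|q|)|q|),\ 0\big).
$$
For $j=k,k+1$, define
$$
A_j(t)=\Lambda_k^3e^{-i\omega_jt}\langle\hat W,e_j\rangle=\Lambda_k^3e^{-i\omega_jt}z_j+o(s).
$$
Both modes are supported in $[0,2x_k]$. By (2.8), (5.2) and (6.1),
$$
\dot A_j=i\kappa\omega_ja_k\chi_k\cos(\Omega t)\,e^{-i\omega_jt}\langle V\Lambda_k^3W,e_j\rangle+o(k^2s).
$$
In particular, $|\dot A_j|\le Ck^2s$.

Fix $\epsilon>0$, and divide $[t_{k+1},t_k]$ into intervals with lengths between $D/B_k$ and $2D/B_k$. On each of them $A_j/s$ and $\chi_k$ vary by $o(1)$. Apply (3.4) on each interval and sum. Since $k^2\tau_k\le1$, the total error is $(O(\epsilon)+o(1))s$. As $\epsilon$ is arbitrary, Gronwall's inequality gives $A_j=A_j^0+o(s)$, where $A^0$ has the same initial values and solves
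$$
\dot A^0_k=\tfrac i2\kappa c_0\,\omega_k\,a_k\chi_k\,\overline{A^0_{k+1}},\qquad
\dot A^0_{k+1}=\tfrac i2\kappa c_0\,\omega_{k+1}\,a_k\chi_k\,\overline{A^0_k}. \tag{6.7}
$$
By the choice of $a_k$,
$$
A_k^0(t_k)=A_k(t_{k+1})\cosh10+ir^{-1/2}\,\overline{A_{k+1}(t_{k+1})}\,\sinh10 .
$$
Also, $r|A_k^0|^2-|A_{k+1}^0|^2$ is constant.

Put $s'=r^{-9}s=\Lambda_k^3|z_{k+1}(t_{k+1})|$. Initially $|A_{k+1}|=s'+o(s)$ and $|A_k|\le s'/2+o(s)$. Since $r^{-1/2}\approx0.816$ and $\sinh10\approx\cosh10\approx11013$, we conclude that
$$
3000\,s'\le s_k\le15000\,s',\qquad \Lambda_k^6|z_{k+1}(t_k)|^2\le\tfrac32s_k^2+2s'^2. \tag{6.8}
$$
As $38<r^9<39$, this gives $s\le s_k\le400s$.

*Step 3: nothing else grows.* Insert (5.2) and (6.4) into (6.6). Recall that $\mathcal V=o(1)$ outside $[0,2x_k]$, and that $\Lambda=\Lambda_k$ on this interval whenever $\chi_k\ne0$. We obtain
$$
\mathcal E(t_k)\le\mathcal E(t_{k+1})-\kappa a_k\Omega\sum_{j=0}^2(2j+1)\Lambda_k^{6-2j}\int\chi_k\sin(\Omega t)\langle VW_j,W_j\rangle\,dt+o(s^2).
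$$
For $j=1,2$, equation (6.3) says that $(\mu q_j,v_j)=iHW_{j-1}+(g_{j-1},0)$. Pairing with $e_l$, for $l=k,k+1$, gives
$$
\Lambda_k^{3-j}|\langle W_j,e_l\rangle|\le C(\omega_k+k^2)\Lambda_k^{-1}s+o(s)=o(s).
$$
Apply (3.3) on the short intervals and sum, as in Step 2. The terms $j=1,2$ contribute $o(s^2)$, and so
$$
\mathcal E(t_k)\le\mathcal E(t_{k+1})+\int2\kappa c_0a_k\Omega\,\chi_k\operatorname{Im}(A_k^0A_{k+1}^0)\,dt+o(s^2).
$$
By (6.7), the integrand is exactly the time derivative of $2|A_k^0|^2+2|A_{k+1}^0|^2$. Since $\mathcal E(t_{k+1})\le6r^{18}s'^2<8900s'^2$, at time $t_k$ we have
$$
\mathcal E\le2\Lambda_k^6\big(|z_k|^2+|z_{k+1}|^2\big)+9000\,s'^2. \tag{6.9}
$$
With (6.8), this gives $\mathcal E(t_k)\le6s_k^2$.

Finally, $W$ is real, and the six vectors $e_j,\bar e_j$ with $|j-k|\le1$ are orthonormal up to $o(1)$. Bessel's inequality gives
$$
\mathcal E\ge2\Lambda_k^6\big(|z_{k-1}|^2+|z_k|^2+|z_{k+1}|^2\big)-o(s^2).
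$$
Comparing with (6.9), we find $\Lambda_k^6|z_{k-1}(t_k)|^2\le4600s'^2\le s_k^2/4$. Thus $\tilde U$ is prepared at $t_k$. ∎

## 7. Proof of Theorem 1

**The seed.** Solve (2.1) with the smooth data
$$
\tilde U(t_{n+1})=U(t_{n+1})+2\delta\operatorname{Re}e_{n+1},\qquad0<\delta\le2\Lambda_{n+1}^{-3}.
$$
At this time $z_{n+1}=(1+o(1))\delta$, $z_n=o(\delta)$ and $\|W\|^2=(2+o(1))\delta^2$.

For $t$ near $t_{n+1}$, the forcing $F$ vanishes everywhere, and $U$ vanishes near $\operatorname{supp}e_{n+1}$. We have $|b'|\le\omega_n$, and hence $|\partial_x^je_{n+1}|\le CB_n^{1/2}\omega_n^j$ for $j\le2$. Computing $W_1$ and $W_2$ from the equation gives
$$
\Lambda_n^{-j}\|W_j\|\le C\delta B_n^{1/2}\omega_n^{-2j}=o(\delta),\qquad j=1,2 .
$$
So $\tilde U$ is prepared at $t_{n+1}$.

**Choosing its size.** Let $J_k=[\frac12\,400^{K-k},1]$. Since $s_{n+1}$ is proportional to $\delta$, there is a compact interval of values of $\delta$ on which $s_{n+1}$ has range $J_{n+1}$.

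Suppose that on some compact interval of $\delta$ the solution is prepared at $t_{k+1}$ and $s_{k+1}$ has range $J_{k+1}$. By Proposition 6.1 and continuous dependence, $s_k$ is continuous on that interval, and its range contains $J_k$. Pass to a compact subinterval on which the range is exactly $J_k$.

By induction, for every $n\ge K$ and every $s\in[\frac12,1]$ there is a smooth solution $\tilde U^{n,s}$ of (2.1) on $[t_{n+1},t_K]\times\mathbb R$ with $s_K=s$. Its initial value is within $\omega_n^{-2}$ of $U^n(t_{n+1})$. Here $U^n$ denotes the background flow, which does not depend on $s$.

**Compactness.** Fix $K$ large. By finite propagation speed, the solutions $\tilde U^{n,s}$ vanish for $|x|\ge\frac34$. By Lemma 5.1 and Proposition 6.1, they are uniformly $o(1)$ and satisfy
$$
|\nabla_{t,x}\tilde U^{n,s}|\le
\begin{cases}Ck^2&\text{on }[t_{k+1},t_k]\times[0,2x_k],\quad K\le k\le n,\\ C&\text{elsewhere.}\end{cases} \tag{7.1}
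$$
Their initial values are uniformly Lipschitz, and $U^n(t_{n+1})$ is $o(1)$ in $W^{1,\infty}$.

Extend $\tilde U^{n,s}$ to $0\le t\le t_{n+1}$ as a function independent of $t$. For every finite $m$ we have $\sum_kk^{2m}x_k<\infty$. So the extensions are bounded in $W^{1,m}$ for every finite $m$, and hence in $C^\alpha$ for every $\alpha<1$.

By the estimate behind (2.3), the media $b_n$ converge in every $C^\alpha$, $\alpha<1$, to a function $b$ that satisfies (2.3). The functions $U^n(t_{n+1})$, $U^n(t_K)$ and $e_K=e_K^n$ are uniformly Lipschitz, with supports in a fixed compact set. Choose one subsequence, independent of $s$, along which they converge uniformly. Call the limits $U_{\rm in}$, $U_{\rm fin}$ and $e$.

For each $s$, pass to a further subsequence along which $\tilde U^{n,s}$ converges uniformly. The limit $\tilde U^s$ solves (2.1), is $C^\alpha$ for all $\alpha<1$, and satisfies (7.1) with $n=\infty$. Moreover,
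$$
\tilde U^s(0)=U_{\rm in},\qquad \Lambda_K^3\big|\langle\tilde U^s(t_K)-U_{\rm fin},e\rangle\big|=s .
$$
These solutions have the same initial data and are pairwise different at time $t_K$.

For each $t>0$ they are Lipschitz on $[t,t_K]\times\mathbb R$. Apply the energy identity for (6.3), with $j=0$ and $F=0$, to the difference of two of them. By Gronwall's inequality, equality at time $t$ would force equality at time $t_K$. So they differ at every positive time.

**Return to the gas.** Multiply $\log b_n$ and $\log b$ by a fixed smooth cutoff equal to $1$ for $x\le1$ and $0$ for $x\ge2$. The solutions are unaffected, since they vanish where the medium has changed. Now $b=1$ outside a compact set.

The change of variable (2.2), normalized to fix the origin, is bi-Lipschitz. At $t=0$ it does not depend on $s$. We obtain functions $(\varrho,u,p)$ with common initial data and with the regularity stated in the theorem. Indeed, the rectangles in (7.1) accumulate only at the origin. The smallness statements, around the state $(1/\gamma,0,1)$, hold when $K$ is large.

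Each $\tilde U^{n,s}$ gives a smooth solution of (1.1). After a time shift by $t_{n+1}$, these solutions converge uniformly on $[0,t_K/2]\times\mathbb R$ along the chosen subsequence. The limits are therefore weak solutions and satisfy every entropy equality.

At each time, the mass coordinate is recovered by integrating $\varrho$ from the undisturbed gas on the far left. So solutions that differ in the variable $x$ also differ in Eulerian variables.

Finally, a dilation of $(t,\mathsf x)$ by a factor at least $1$ makes the time interval contain $[0,T]$ without increasing any of the norms. A change of units and a Galilean transformation give any constant state with $\bar\varrho,\bar p>0$. ∎
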